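\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcounter{claim}[theorem]
\renewcommand{\theclaim}{(\thetheorem.\arabic{claim})}
\newenvironment{claim}{\begin{trivlist}\refstepcounter{claim}
\item[\hskip\labelsep{\bfseries\theclaim}]}{\end{trivlist}}
\newcommand{\qedc}{\hfill$\diamond$\medskip}

\newcommand{\Suz}{\mathrm{Suz}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Dih}{\mathrm{Dih}}
\newcommand{\Syl}{\mathrm{Syl}}
\newcommand{\GF}{\mathrm{GF}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GU}{\mathrm{GU}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PSU}{\mathrm{PSU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
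\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}

\title{A characterization of $\Suz$ by its $2$-local amalgam}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suzuki's sporadic simple group, $\Suz$, is shown to be the only non-trivial finite completion of its amalgam of three maximal $2$-local subgroups. It follows that the universal completion, a chamber-transitive lattice on an exotic building of type $\wt C_2$, is virtually simple.
\end{abstract}

\maketitle

\section{Introduction}

Tits' local approach to buildings \cite{TitsLocal} prompted a search for finite geometries which are not buildings, although their rank $2$ residues are generalized polygons. Among the earliest finds were the geometry of Ronan and Smith \cite{RonanSmith} for the sporadic Suzuki group and those of Kantor \cite{Kantor81} for $\PSU_4(3)$ and the Lyons group. Each of these is covered by a two-dimensional Euclidean building, on which the universal completion of the amalgam of vertex stabilizers acts as a chamber-transitive lattice. For $\PSU_4(3)$ Kantor \cite{Kantor85} showed that the lattice is arithmetic, so that the amalgam has infinitely many finite completions. The two sporadic amalgams, by contrast, are absent from the list of chamber-transitive lattices on Bruhat--Tits buildings given by Kantor, Liebler and Tits \cite{KLT}: their buildings are \emph{exotic}. The problem of finding finite quotients of lattices on possibly exotic buildings was raised by Kantor in 1986 \cite[Problem C.6.2]{Kantor86}. Our main result determines all such quotients for the lattice belonging to the Suzuki group.

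Let $\cA$ be the amalgam formed by the three maximal subgroups
$$P_1\sim 2^{4+6}{:}3\Alt(6),\quad P_2\sim 2^{2+8}{:}(\Alt(5)\times\Sym(3)),\quad P_3\sim 2^{1+6}_-.\PSU_4(2)$$
of $\Suz$ which contain a given Sylow $2$-subgroup.

\begin{theorem}\label{Main}
Suppose that $G$ is a non-trivial finite completion of $\cA$. Then $G$ is isomorphic to $\Suz$.
\end{theorem}

Here a \emph{completion} of $\cA$ is a group generated by the image of a map from $P_1\cup P_2\cup P_3$ which restricts to a homomorphism on each $P_i$. Thus Theorem~\ref{Main} assumes nothing about the Sylow subgroups, the local subgroups or the composition factors of $G$. In geometric language, it says that the Ronan--Smith geometry, regarded as a simplicial complex, has no proper connected finite cover, even though its universal cover is infinite. Combining it with the Normal Subgroup Theorem of L\'ecureux and Witzel \cite{LW} we obtain the following.

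\begin{theorem}\label{Simple}
Let $\Gamma$ be the universal completion of $\cA$ and let $K$ be the kernel of the natural map $\Gamma\to\Suz$. Then the following hold.
\begin{enumerate}
\item $K$ is an infinite, finitely presented, torsion-free simple group. In particular, $\Gamma$ is virtually simple and is not residually finite.
\item $\Gamma$ and $\Suz$ are the only non-trivial completions of $\cA$.
\item Every finite dimensional representation of $\Gamma$, over any field, factors through $\Suz$.
\end{enumerate}
\end{theorem}

Bader, Caprace and L\'ecureux \cite{BCL} proved that cocompact lattices on exotic buildings of type $\wt A_2$ are not linear, and conjectured that they are virtually simple \cite[Conjecture 1.5]{BCL}. The conjecture was extended to all non-arithmetic cocompact lattices on irreducible Euclidean buildings of dimension at least $2$ in \cite[Conjecture B]{LW}, where it is reduced, for exotic buildings, to the failure of residual finiteness. In types $\wt C_2$ and $\wt G_2$, even non-linearity is obtained in \cite{LW} only under an extra hypothesis. To our knowledge, the only cases of the conjecture settled in the literature are those on the five $\wt C_2$-buildings of Titz Mite and Witzel \cite{TMW}. These buildings, none of which is chamber-transitive, were constructed by computer around lattices in products of trees already known not to be residually finite. Titz Mite and Witzel point out that it remains open how to find a non-trivial element of the finite residual of an exotic lattice which is given in advance. Theorem~\ref{Simple} confirms the conjecture for one of the oldest exotic lattices and identifies its finite residual exactly. We do not settle the general conjecture, nor the case of the Lyons group.

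The proof is $3$-local. Let $X$ be a subgroup of order $3$ in $P_1\cap P_2\cap P_3$. Its centralizer in $\Suz$ has shape $3.\PSU_4(3)$, and modulo $X$ it carries Kantor's arithmetic amalgam. The congruence subgroup property therefore restricts the corresponding subgroup of a finite completion. Inside the arithmetic group is a subgroup generated by two parabolic subgroups of $\PSL_3(4)$. In every finite quotient this subgroup covers the congruence subgroup of level $3$, and yet in any completion of $\cA$ it commutes with a copy of $\Alt(4)$. These two facts force the congruence subgroup to vanish. The device of playing a subgroup with large profinite closure against its centralizer is familiar for products of trees from the work of Wise \cite{Wise}, Burger and Mozes \cite{BM} and Radu \cite{Radu}. That Zariski dense subgroups have large congruence closure is the theorem of Matthews, Vaserstein and Weisfeiler \cite{MVW}; we need the exact closure, and so we calculate it directly.

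Section~2 contains background material. It opens with the Normal Subgroup Theorem, which is used only for Theorem~\ref{Simple}, and the required case of the congruence subgroup property, Theorem~\ref{CSP}. Lemmas~\ref{USylow}--\ref{point} concern $\PSU_4(3)$, and Lemmas~\ref{parabolics}--\ref{cover} concern $\Suz$ and the Patterson graph, whose vertices are the conjugates of $X$. All the arithmetic is confined to Section~3, the outcome being Theorem~\ref{closure}. In Section~4 we locate the hypotheses of that theorem within $\cA$ and deduce, in Lemma~\ref{Rtrivial}, that the normalizer of $X$ lifts isomorphically to any finite completion lying over $\Suz$. In Section~5 we make the cosets of this lift into a graph which is locally isomorphic to the Patterson graph. Lemma~\ref{cover} then provides the final identification.

Shapes of groups and names of conjugacy classes are as in the {\sc Atlas} \cite{Atlas}, and $\sim$ means ``has shape''. We write $\Sym(n)$ and $\Alt(n)$ for the symmetric and alternating groups of degree $n$, and $\Dih(n)$ for the dihedral group of order $n$. Groups act on the right. In an amalgam formed by subgroups of a group, any two members are amalgamated over their intersection.

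\section{Preliminary Results}

\begin{theorem}[L\'ecureux--Witzel]\label{NST}
Suppose that a group acts properly and cocompactly on an irreducible two-dimensional Euclidean building. Then each of its normal subgroups either has finite index, or is finite and acts trivially on the building.
\end{theorem}

\begin{proof} See \cite[Theorem A]{LW}. \end{proof}

Throughout, $\OO_6$, $\SO_6$ and $\Spin_6$ refer to the quadratic form $q=x_1^2+\dots+x_6^2$. For an odd prime $p$, the group $\Spin_6(\ZZ/p)$ is $\SL_4(p)$ if $p\equiv 1\pmod 4$ and $\SU_4(p)$ if $p\equiv 3\pmod 4$. Over $\QQ_2$ the signed discriminant $-1$ of $q$ is not a square, and so $q$ has Witt index $2$.

\begin{theorem}\label{CSP}
Let $\Sigma=\Spin_6(\ZZ[1/2])$ and, for odd $m$, let $\Sigma(m)$ be the kernel of the reduction map $\Sigma\to\Spin_6(\ZZ/m)$. Then these maps are surjective, and every subgroup of finite index in $\Sigma$ contains some $\Sigma(m)$.
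\end{theorem}

\begin{proof}
As an algebraic group over $\QQ$, $\Spin_6$ is the special unitary group of a $4$-dimensional hermitian form over $\QQ(\sqrt{-1})$. It has rank $2$ over $\QQ_2$ and is isotropic at every odd prime. Surjectivity is the Strong Approximation Theorem \cite[\S7.4]{PlR}. The congruence kernel for the set of places $\{\infty,2\}$ is central by the extension of Kneser's method \cite{Kneser79} to special unitary groups of dimension at least $4$; see \cite[\S9.5]{PlR}. Also $\Spin_6(\QQ)$ has no proper non-central normal subgroups \cite{Kneser56}. Hence the congruence kernel is dual to the metaplectic kernel \cite[Theorem 2]{PrR2}. Since $\Spin_6$ is isotropic over $\QQ_2$, the metaplectic kernel is trivial by the theorem of Prasad and Rapinchuk \cite{PrR1}, \cite[Theorem 3]{PrR2}.
\end{proof}

The next three lemmas are about $U=\PSU_4(3)$. From \cite{Atlas}, $U$ has one class of involutions and its Sylow $2$-subgroups have order $2^7$. Its maximal subgroups of odd index are the involution centralizers, which are soluble of order $1152$, and two classes of subgroups $2^4{:}\Alt(6)$. Its subgroups isomorphic to $\PSL_3(4)$ are maximal. We shall often use that exactly two subgroups of $\Alt(6)$ lie strictly between a given Sylow $2$-subgroup and $\Alt(6)$. Both have order $24$; one is the stabilizer of a pair and the other of a partition into three pairs.

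\begin{lemma}\label{USylow}
Let $T\in\Syl_2(U)$. Then $|Z(T)|=2$ and $T$ has exactly two elementary abelian subgroups $E_1$ and $E_2$ of order $2^4$, both of which contain $Z(T)$. The maximal subgroups of $U$ containing $T$ are $U_i=N_U(E_i)\sim 2^4{:}\Alt(6)$, for $i=1,2$, and $U_3=C_U(Z(T))$.
\end{lemma}

\begin{proof}
Choose non-conjugate subgroups $U_1$ and $U_2$ of shape $2^4{:}\Alt(6)$ containing $T$, and put $E_i=O_2(U_i)$. As involution centralizers are soluble, $E_i$ is a faithful module for $\Alt(6)$. On such a module an involution has fixed space of dimension $2$ and a Sylow $2$-subgroup has fixed space of dimension $1$. So $Z(T)\le E_i$ and $|Z(T)|=2$.

Let $E\neq E_1$ be elementary abelian of order $2^4$ in $T$. Then $|E\cap E_1|\le 4$, and so $EE_1/E_1$ is a fours group centralizing a subgroup of order $4$ in $E_1$. Since $|Z(T)|=2$, only one of the two fours groups in $T/E_1\cong\Dih(8)$ has this property. Hence $EE_1=E_2E_1$. For $e\in E_2\setminus E_1$ we have $C_{E_1}(e)=E_1\cap E_2$, so all the involutions of $E_1E_2$ lie in $E_1\cup E_2$. Thus $E=E_2$, and the last statement follows from the list of maximal subgroups of odd index.
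\end{proof}

\begin{lemma}\label{L34}
With the notation of Lemma~\ref{USylow}, suppose that $\PSL_3(4)\cong L\le U$ and $T\cap L\in\Syl_2(L)$. For $i=1,2$ put $L_i=L\cap U_i$. Then $E_i\le L$, $L_i/E_i\cong\SL_2(4)$ and $L_i$ is transitive on $E_i^\#$. Furthermore, $L=\langle L_1,L_2\rangle$ and $|L_i:L_1\cap L_2|=5$.
\end{lemma}

\begin{proof}
The unipotent radicals of the two maximal parabolic subgroups of $L$ containing $T\cap L$ are elementary abelian of order $2^4$. By Lemma~\ref{USylow} they are $E_1$ and $E_2$. So these parabolic subgroups are $L_1$ and $L_2$.
\end{proof}

\begin{lemma}\label{point}
Let $W$ be the stabilizer in $U$ of an isotropic point $\alpha$ of the natural unitary space, and let $z\in W$ be an involution. Then the following hold.
\begin{enumerate}
\item All involutions of $W$ are conjugate in $W$, and $z$ centralizes every normal subgroup of $W$ of order $3$.
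\item $z$ fixes an isotropic point $\beta\neq\alpha$ which is perpendicular to $\alpha$.
\item If $d\in W$ has order $3$ and is inverted by $z$, then $W=\langle C_W(z),d\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $O=O_3(W)$ is extraspecial of order $3^5$. A Levi complement is the image of the group of block diagonal matrices $\mathrm{diag}(\lambda,h,\lambda^{-3})$, where $\lambda\in\GF(9)^\#$, $h\in\GU_2(3)$ and $\det h=\lambda^2$. Sending such a matrix to $\lambda^{-1}h$ identifies $W/O$ with a subgroup of order $48$ in $\SL_2(9)$, acting naturally on $O/Z(O)$. Hence $zO$ is the unique involution of $W/O$, and $z$ inverts $O/Z(O)$ and centralizes $Z(O)$. This gives (1), and also $W=OC_W(z)$.

As $z$ acts as a scalar on $\alpha^\perp/\alpha$, it fixes every totally isotropic line on $\alpha$. Such a line has nine further points, so (2) holds.

The Sylow $2$-subgroups of $W/O$ are quaternion of order $16$ and act faithfully on every composition factor of $O/Z(O)$. They do not embed in $\GL_2(3)$, and so $O/Z(O)$ is an irreducible $\GF(3)C_W(z)$-module. Since $d$ is inverted by $z$, we have $d\in O\setminus Z(O)$. Now (3) follows.
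\end{proof}

We now fix notation for the rest of the paper. Put $G_0=\Suz$, let $S\in\Syl_2(G_0)$ be contained in $P_1\cap P_2\cap P_3$, and set $B=N_{G_0}(S)$, $P_{ij}=P_i\cap P_j$, $Q_i=O_2(P_i)$ and $Z_i=Z(Q_i)$. The facts about $G_0$ that we take from the literature are listed in the next two lemmas.

\begin{lemma}\label{parabolics} The following hold.
\begin{enumerate}
\item $B=P_1\cap P_2\cap P_3$ has order $2^{13}.3$, $|P_{12}:B|=|P_{13}:B|=3$, $|P_{23}:B|=5$ and $P_i=\langle P_{ij},P_{ik}\rangle$ for $\{i,j,k\}=\{1,2,3\}$.
\item $Z_3<Z_2<Z_1$ are elementary abelian of orders $2$, $2^2$ and $2^4$, and $P_i=N_{G_0}(Z_i)$.
\item $P_1/Q_1$ is the non-split triple cover of $\Alt(6)$.
\item In $P_2/Q_2=\Alt(5)\times\Sym(3)$ we have $P_{12}/Q_2=\Alt(4)\times\Sym(3)$ and $P_{23}/Q_2=\Alt(5)\times 2$.
\item $Q_3$ is extraspecial of order $2^7$, and $Q_3/Z_3$ is the natural module for $P_3/Q_3\cong\Omega_6^-(2)\cong\PSU_4(2)$.
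\item In the coset geometry of $G_0$ with respect to $P_1$, $P_2$ and $P_3$, the residues at $P_1$ and $P_3$ are thick generalized quadrangles and the residue at $P_2$ is a generalized digon.
\end{enumerate}
\end{lemma}

\begin{proof} See \cite{RonanSmith}, \cite{Wilson} and \cite{Yoshiara}. \end{proof}

Let $\cD$ be the set of subgroups of $G_0$ generated by an element of class $3A$. Joining distinct members of $\cD$ when they commute makes $\cD$ into the \emph{Patterson graph}.

\begin{lemma}\label{Suzfacts} Let $X\in\cD$. Then the following hold.
\begin{enumerate}
\item $C_{G_0}(X)/X\cong U$ and $|N_{G_0}(X):C_{G_0}(X)|=2$. Every subgroup of order $3$ whose centralizer has order divisible by $5$ is in $\cD$.
\item $G_0$ has two classes of elements of order $5$, with centralizers of orders $1800$ and $300$.
\item $G_0$ has subgroups $\Alt(4)\times\PSL_3(4)$, $\Alt(5)\times\Alt(6)$ and $\Alt(6)\times(3^2{:}4)$, each of index $2$ in a maximal subgroup.
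\item $G_0$ acts distance-transitively on $\cD$, which has intersection array
$$\{280,243,144,10;\,1,8,90,280\}.$$
There are $280$, $8505$, $13608$ and $486$ vertices at distance $1$, $2$, $3$ and $4$ from $X$ respectively.
\item $C_{G_0}(X)/X$ acts on the neighbours of $X$ as $U$ acts on isotropic points. Two neighbours are adjacent precisely when the corresponding points are perpendicular.
\end{enumerate}
\end{lemma}

\begin{proof} For (1), (2) and (3) see \cite{Atlas} or \cite{Wilson}. For (4) and (5) see \cite[\S13.7]{BCN} and \cite{BJK}. \end{proof}

\begin{lemma}\label{chain} The following hold.
\begin{enumerate}
\item Two members of $\cD$ at distance $4$ generate a subgroup $A\cong\Alt(4)$ with $C_{G_0}(A)\cong\PSL_3(4)$.
\item There is a subgroup $F\times D$ of $G_0$, with $F=\Alt(6)$ and $D$ a Frobenius group of order $36$, such that
$$\langle(1,2,3)\rangle,\ \langle(2,3,4)\rangle,\ \langle(3,4,5)\rangle,\ \langle(4,5,6)\rangle$$
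are members of $\cD$, consecutive ones being at distance $4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that the order of a vertex stabilizer is divisible by neither $5^2$ nor $7^2$.

Let $A\times L\cong\Alt(4)\times\PSL_3(4)$ be as in Lemma~\ref{Suzfacts}(3). The subgroups of order $3$ in $A$ are in $\cD$, and the stabilizer of two of them has order divisible by $7$. As $7$ divides $280$, $8505$ and $13608$, they are at distance $4$. If $X$ is one of them, then $C_{G_0}(A)$ embeds in $C_{G_0}(X)/X\cong U$. It contains $L$ with index at most $2$, because $|N_{G_0}(A):A\times L|=2$. Since $\PSL_3(4)$ is maximal in $U$, we get $C_{G_0}(A)=L$. Distance-transitivity now gives (1).

Let $F_0\times D_0\cong\Alt(5)\times\Alt(6)$ and $F\times D\cong\Alt(6)\times(3^2{:}4)$ be as in Lemma~\ref{Suzfacts}(3). The elements of order $5$ in $F_0$ and in $F$ have centralizers of order divisible by $9$. So, by Lemma~\ref{Suzfacts}(2), we may suppose that $F\cap F_0$ contains an element $x$ of order $5$, and then $C_{G_0}(x)=\langle x\rangle\times D_0$. Hence $D\le D_0$, and $D$ is a Frobenius group. Now $F_0$ is a perfect subgroup of $N_{G_0}(D)\sim(F\times D).2$, and so $F_0\le F$. Identify $F$ with $\Alt(6)$ so that $F_0$ fixes the point $6$. The $3$-cycles of $F_0$ centralize $D_0$ and therefore generate members of $\cD$. The stabilizer of two such members has order divisible by $5$, so they are at distance $3$ or $4$. By (1), those generating $F_0$ are at distance $3$. Distance-transitivity then puts those generating $\Alt(4)$ at distance $4$. Conjugating in $F$, we obtain (2).
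\end{proof}

Our last lemma says that the Patterson graph is simply connected. No novelty is claimed for it (compare the uniqueness theorems in \cite{Aschbacher} and \cite{BJK}), but there is a short direct proof. For a vertex $w$ of a graph $\cE$, we write $\cE(w)$ for the subgraph induced on the neighbours of $w$.

\begin{lemma}\label{cover}
Suppose that $\cE$ is a connected graph and $\rho:\cE\to\cD$ is a graph morphism which maps $\cE(\omega)$ isomorphically onto $\cD(\rho(\omega))$ for every vertex $\omega$. Then $\rho$ is an isomorphism.
\end{lemma}

\begin{proof}
By Lemma~\ref{Suzfacts}(5), each $\cD(w)$ is strongly regular with parameters $(280,36,8,4)$, and so has eigenvalues $36$, $8$ and $-4$, the first being simple. Fix $u\in\cD$. For $w$ at distance $i$ from $u$, let $w^-$ and $w^0$ consist of the neighbours of $w$ at distance $i-1$ and $i$ from $u$ respectively.

\begin{claim}\label{descent}
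If $i\ge 2$, then $w^-$ is connected and every vertex of $w^0$ has a neighbour in $w^-$.
\end{claim}

When $i=4$ we have $w^-=\cD(w)$ and there is nothing to prove. For $y\in w^0$, let $\nu(y)$ be the number of neighbours of $y$ in $w^-$. If $w^-$ has $c$ vertices and is regular of valency $d$, then counting in $\cD(w)$ gives
\begin{align*}
\sum_{y\in w^0}\nu(y)&=c(36-d),\\
\sum_{y\in w^0}\nu(y)(\nu(y)-1)&=c\bigl(8d+4(c-1-d)\bigr)-cd(d-1).
\end{align*}

Let $i=2$. Then $c=8$ and $|w^0|=128$. For $v\in w^-$ the vertices $u$ and $w$ have four common neighbours in $\cD(v)$, so $d=4$ and $w^-$ is connected. Both sums equal $256$. Hence $\sum(\nu(y)-2)^2=0$, and $\nu(y)=2$ for all $y\in w^0$.

Let $i=3$, so that $c=90$ and $|w^0|=180$, and take $v\in w^-$. There are $8\cdot 4$ pairs $(x,y)$ with $x\in v^-$ and $y\in\cD(v)$ adjacent to both $x$ and $w$. The vertices $y$ which occur are the neighbours of $v$ in $w^-$, and by the case $i=2$ each occurs twice. So $d=16$. Were $w^-$ disconnected it would have $16$ as a multiple eigenvalue, contrary to interlacing. The two sums are $1800$ and $16200$, whence $\sum(\nu(y)-10)^2=0$. This proves \ref{descent}.\qedc

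Choose $\wh u\in\rho^{-1}(u)$. We show by induction on $i$ that all geodesics from $u$ to a vertex $w$ at distance $i$ lift to paths from $\wh u$ with the same end $\wh w$, and that $\wh w$ and $\wh y$ are adjacent for $y\in w^0$. This is clear for $i\le 1$. Let $i\ge 2$. If $v,v'\in w^-$ are adjacent, then so are their lifts, and these lifts have the same neighbour above $w$. As $w^-$ is connected, $\wh w$ is well defined. If $y\in w^0$, then by \ref{descent} both $\wh w$ and $\wh y$ lie in $\cE(\wh v)$ for some $v\in w^-$, and so they are adjacent. Hence the vertices $\wh w$ form a connected component of $\cE$, and the lemma follows.
\end{proof}

\section{An arithmetic amalgam}

The purpose of this section is to prove Theorem~\ref{closure}, which will be applied to the centralizer of a member of $\cD$. We use the notation of Lemmas~\ref{USylow} and \ref{L34}. The first step, \ref{arith}, is due to Kantor \cite{Kantor85}; we give a proof because we need the identification in explicit form. The lifting argument in \ref{lifting} is Serre's \cite[IV.3.4]{Serre}.

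\begin{theorem}\label{closure}
Let $\Lambda$ be the universal completion of the amalgam $\{U_1,U_2,U_3\}$, let $\Lambda_0$ be the kernel of the natural map $\Lambda\to U$, and let $M$ be the subgroup of $\Lambda$ generated by the copies of $L_1$ and $L_2$. If $\theta$ is a homomorphism from $\Lambda$ to a finite group, then
$$\theta(\Lambda_0)\le\theta(M)\quad\text{and}\quad\theta(\Lambda_0)=[\theta(\Lambda_0),\theta(\Lambda)].$$
\end{theorem}

\begin{proof}
Let $e_1,\dots,e_6$ be the standard basis of $\QQ^6$ and let $\Omega$ be the group of elements of $\SO_6(\ZZ[1/2])$ with trivial spinor norm. So $\Omega$ is the image of $\Sigma$, and $\overline\Omega=\Omega/\langle-1\rangle$ is $\Sigma/Z(\Sigma)$. The group $Z(\Sigma)$ has order $4$ and maps onto the centre of $\Spin_6(\ZZ/p)$ for each odd prime $p$. Thus, by Theorem~\ref{CSP}, reduction modulo $p$ maps $\overline\Omega$ onto a simple group $Y_p$, which is $\PSL_4(p)$ or $\PSU_4(p)$. In particular, $Y_3\cong U$. By Minkowski's Lemma, each of these reductions is injective on finite subgroups.

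The reflections in $e_1$ and $e_1-e_2$ have spinor norms $1$ and $2$. Hence $\Omega\cap\OO_6(\ZZ)$ is generated by the even sign changes and the even permutations of the coordinates. Let $\Lambda_1\sim 2^4{:}\Alt(6)$ be its image in $\overline\Omega$.

\begin{claim}\label{arith}
After interchanging $U_1$ and $U_2$ if necessary, we may identify $\Lambda$ with $\overline\Omega$ so that $\Lambda\to U$ is reduction modulo $3$ and $\Lambda_1$ is the copy of $U_1$.
\end{claim}

Let $\cB$ be the Bruhat--Tits building of $\Spin_6$ over $\QQ_2$. This group is quasi-split of rank $2$ and splits over the ramified extension $\QQ_2(\sqrt{-1})$. So $\cB$ has type $\wt C_2$ and every edge lies in exactly three chambers \cite{TitsCorvallis}. The three vertices of a chamber therefore lie in $45$, $45$ and $9$ chambers. The action of $\overline\Omega$ on $\cB$ is faithful and type-preserving, and has finite stabilizers because $q$ is definite. An element of odd order which fixes a chamber fixes all adjacent chambers, and so is trivial. Thus chamber stabilizers are $2$-groups.

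Being finite, $\Lambda_1$ fixes a vertex $v$. Its orbits on chambers have length divisible by $45$, so $v$ lies in $45$ chambers and $\Lambda_1$ permutes them transitively. As fixed point sets are convex, $v$ is the only point fixed by $\Lambda_1$. Let $\Omega_2$ be the image of $\Spin_6(\QQ_2)$ in $\SO_6(\QQ_2)$. The bounded group $\Omega_2\cap\OO_6(\ZZ_2)$ fixes a point of $\cB$, and this point can only be $v$.

Let $h\in\Omega_2$. The lattice in $\QQ^6$ whose completions are $\ZZ_2^6h$ and, for odd $p$, $\ZZ_p^6$ is positive definite and unimodular of rank $6$. It is therefore isometric to $\ZZ^6$ \cite[\S106]{OMeara}, and so equals $\ZZ^6\gamma$ for some $\gamma\in\OO_6(\ZZ[1/2])$. The spinor norm of $\gamma$ is positive and has even valuation at each odd prime, so it is $1$ or $2$ modulo squares. Multiplying $\gamma$ on the left by an element of $\OO_6(\ZZ)$, we may suppose that $\gamma\in\Omega$. Then $h\gamma^{-1}\in\Omega_2\cap\OO_6(\ZZ_2)$ and $vh=v\gamma$. Hence $\overline\Omega$ is transitive on the vertices of the same type as $v$, and so on chambers. Since $\cB$ is simply connected, $\overline\Omega$ is the universal completion of the amalgam of the stabilizers of the vertices of a chamber on $v$ \cite[Chapter II.12]{BH}.

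The stabilizer of this chamber is a $2$-group which embeds in $Y_3$ and contains a Sylow $2$-subgroup of $\Lambda_1$. So it has order $2^7$, and we identify $Y_3$ with $U$ in such a way that it maps to $T$. The vertex stabilizers are then $\Lambda_1$, a second group $\Lambda_2$ of order $5760$, and a group $\Lambda_3$ of order $1152$. Since $\Lambda_1$ and $\Lambda_2$ between them contain the three edge stabilizers, they generate $\overline\Omega$. By Lemma~\ref{USylow} their images are $U_1$ and $U_2$ in some order. As $\Alt(6)$ has no subgroup of index $5$, the image of $\Lambda_3$ is $U_3$. Finally, for $i\neq j$ we have $|\Lambda_i\cap\Lambda_j|=3|T|\ge|U_i\cap U_j|$. So reduction modulo $3$ is an isomorphism of amalgams, and \ref{arith} holds.\qedc

We keep the notation $\Lambda_2$ and $\Lambda_3$, regard $T$, $E_1$ and $E_2$ as subgroups of $\Lambda$, and write $M_i\le\Lambda_i$ for the copy of $L_i$. For odd $p$, let $\mathfrak g_p$ be the Lie algebra of $\Spin_6$ over $\GF(p)$. It is the exterior square of $\GF(p)^6$.

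\begin{claim}\label{irred}
$M_1$ is transitive on the fifteen pairs of coordinates, and is absolutely irreducible on $\mathfrak g_p$ for every odd prime $p$.
\end{claim}

The group $E_1$ consists of the even sign changes modulo $-1$, so its involutions correspond to the pairs of coordinates. The first assertion now follows from Lemma~\ref{L34}. The vectors $e_i\wedge e_j$ afford fifteen distinct characters of $E_1$, and these are permuted transitively by $M_1$. This gives the second assertion.\qedc

\begin{claim}\label{mod9}
The preimage of $M$ in $\Omega$ contains an element which is congruent to $1$ modulo $3$ but not modulo $9$.
\end{claim}

Since $\Lambda_1\cap\Lambda_3$ centralizes $Z(T)\le E_1$, it is the stabilizer in $\Lambda_1$ of a pair of coordinates. So $\Lambda_1\cap\Lambda_2$ is the stabilizer in $\Lambda_1$ of a partition into three pairs. We number the coordinates so that this partition is $\tau_0=\{12,34,56\}$. Put
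$$f_{2i-1}=e_{2i-1}+e_{2i},\qquad f_{2i}=e_{2i-1}-e_{2i}\qquad(1\le i\le 3),$$
and let $s$ be the linear map sending each $e_i$ to $f_i$. Then $s$ is a similarity of $q$ with $s^2=2$, so it normalizes $\Omega$. It also normalizes the group $\Dih(8)\wr\Sym(3)$ of all elements of $\OO_6(\ZZ)$ which preserve $\tau_0$. Hence $s$ normalizes $\Lambda_1\cap\Lambda_2$. Thus $E_1^s$ is a normal $2$-subgroup of $\Lambda_1\cap\Lambda_2$ other than $E_1$, and Lemma~\ref{USylow} gives $E_1^s=E_2$. The normalizer of $E_1$ in $\Lambda$ permutes the coordinate axes and so equals $\Lambda_1$. Therefore $\Lambda_2=\Lambda_1^s$, and this group acts monomially on $f_1,\dots,f_6$.

For a partition $\tau$ into three pairs, let $E(e,\tau)$ be the group of even sign changes, modulo $-1$, of the orthogonal basis $\{e_i\pm e_j\mid ij\in\tau,\ i<j\}$. Define $E(f,\tau)$ in the same way using $f_1,\dots,f_6$. So $E(e,\tau_0)=E_2$ and $E(f,\tau_0)=E_1$ are contained in $M$. Since $|M_1:M_1\cap M_2|=5$, the partition $\tau_0$ has at most five images under $M_1$. By \ref{irred} there are exactly five, and each pair occurs in just one of them. Let $\tau$ be the image containing the pair $13$. It does not contain $56$, so it contains $\{2,j\}$ for some $j\in\{5,6\}$. Moreover $E(e,\tau)$ is an $M_1$-conjugate of $E_2$, and so lies in $M$. The same argument, applied to $M_2$ and $f_1,\dots,f_6$, shows that $E(f,\tau')\le M$ for a partition $\tau'$ containing $13$ and $\{2,k\}$ with $k\in\{5,6\}$.

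Set
\begin{align*}
w_1&=e_1-e_3,& u_1&=f_2+f_k=e_1-e_2+e_5\pm e_6,\\
w_2&=e_2+\varepsilon e_j,& u_2&=f_1+f_3=e_1+e_2+e_3+e_4,
\end{align*}
where $\varepsilon=\pm1$ is chosen so that $w_2$ is perpendicular to $u_1$. Let $a$ be the product of the reflections in $w_1$ and $w_2$, and let $b$ be the product of the reflections in $u_1$ and $u_2$. Then $g=ab$ lies in the preimage of $M$. The planes $\langle w_1,u_1\rangle$ and $\langle w_2,u_2\rangle$ are perpendicular, and $q(w_i)=2$, $q(u_i)=4$ and $w_i\cdot u_i=1$. So $g$ rotates each plane through an angle $2\phi$ with $\cos^2\phi=1/8$, and is trivial on the orthogonal complement of their sum. As $2\cos2\phi=-3/2$, we have
$$(g-1)(g^2+\tfrac32g+1)=0\quad\text{and}\quad\mathrm{tr}(g^2)=\tfrac52.$$
The first equation yields $g^4-1=-\frac32g(g^2-1)$, and the second shows that $g^2\not\equiv1\pmod 3$. Hence $g^4$ is the required element.\qedc

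\begin{claim}\label{modp}
If $p\ge5$, then $M$ maps onto $Y_p$.
\end{claim}

Otherwise the image of $M$ lies in a maximal subgroup $Y$ of $Y_p$. These are listed in \cite[Tables 8.8--8.11]{BHR}. The reducible, imprimitive and field extension subgroups, and the stabilizers of symplectic or quadratic forms, are not absolutely irreducible on $\mathfrak g_p$. So they are excluded by \ref{irred}. As the field is prime, the remaining possibilities for $Y$ are $\Alt(7)$, $\PSU_4(2)$, $2^4.\Alt(6)$ and $2^4.\Sym(6)$.

Recall that $T$, $M_1$ and $M_2$ embed in $Y_p$. A Sylow $2$-subgroup of $M_1$ has order $2^6$ and centre of order $4$. This rules out $\Alt(7)$, and also $\PSU_4(2)$, whose Sylow $2$-subgroups have order $2^6$ and centre of order $2$. In the last two cases, note that $M_i$ does not embed in $\Sym(6)$ and that $E_i$ is its unique minimal normal subgroup. So both $E_1$ and $E_2$ map onto $O_2(Y)$, which is impossible as $T$ embeds in $Y_p$.\qedc

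By Theorem~\ref{CSP}, the kernel of the composite of $\Sigma\to\Lambda$ and $\theta$ contains some $\Sigma(m)$. We may take $m$ to be an odd square divisible by $3$. Then $\Sigma/\Sigma(m)=\prod_{p\mid m}J_p$, where $J_p=\Spin_6(\ZZ/m_p)$ and $m_p$ is the $p$-part of $m$. Let $I_p$ be the kernel of $J_p\to\Spin_6(\ZZ/p)$. The layers of the congruence filtration of $I_p$ are copies of $\mathfrak g_p$, and the $p$th power map carries each onto the next. So $\Phi(I_p)$ is the kernel of reduction modulo $p^2$, and $I_p/\Phi(I_p)\cong\mathfrak g_p$.

\begin{claim}\label{lifting}
Let $p\ge5$ divide $m$. Then no proper subgroup of $J_p$ maps onto $\Spin_6(\ZZ/p)$. Consequently every non-trivial quotient of $J_p$ maps onto $Y_p$.
\end{claim}

Suppose that $J\le J_p$ maps onto $\Spin_6(\ZZ/p)$, and let $x\in J$ map to a root element. The image of $x$ in $\SO_6(\ZZ/m_p)$ is $1+u$, where $u\not\equiv0$ and $u^2\equiv0\pmod p$. Since $p\ge5$, the binomial theorem gives $(1+u)^p\equiv1+pu\pmod{p^2}$. So $x^p\in I_p\setminus\Phi(I_p)$. As $J$ is irreducible on $\mathfrak g_p$, we get $I_p\le J$ and $J=J_p$. It follows that a maximal normal subgroup of $J_p$ contains $I_p$, and the second assertion holds because $\Spin_6(\ZZ/p)$ is quasisimple.\qedc

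Let $M^*$ be the image in $\Sigma/\Sigma(m)$ of the preimage of $M$ in $\Sigma$, and let $M^*_p$ be its projection to $J_p$. By \ref{mod9}, $M^*_3\cap I_3\not\le\Phi(I_3)$, and so $I_3\le M_3^*$ by \ref{irred}. For $p\ge5$ we have $M_p^*=J_p$ by \ref{modp} and \ref{lifting}. The only non-abelian composition factor of $M_3^*$ is $\PSL_3(4)$, and that of $J_p$ is $Y_p$. These groups are pairwise non-isomorphic. Adjoining one prime at a time, we deduce from \ref{lifting} and Goursat's Lemma that
$$M^*=M_3^*\times\prod_{p\neq3}J_p\ \ge\ I_3\times\prod_{p\neq3}J_p=\Sigma(3)/\Sigma(m).$$
Since $\Lambda_0$ is the image of $\Sigma(3)$, this shows that $\theta(\Lambda_0)\le\theta(M)$. Finally, $[I_3,J_3]=I_3$ by \ref{irred}, and $J_p$ is perfect for $p\ge5$ by \ref{lifting}. Hence $\theta(\Lambda_0)=[\theta(\Lambda_0),\theta(\Lambda)]$.
\end{proof}

\section{The centralizer of $X$}

We now begin the proof of Theorem~\ref{Main}. Let $X\in\Syl_3(B)$ and put $H=N_{G_0}(X)$, $C=C_{G_0}(X)$, $T=C_S(X)$, $C_1=C\cap P_1$ and $C_3=C\cap P_3$. Let $z$ be the involution in $Z_3$, so that $P_3=C_{G_0}(z)$. Our first three lemmas take place inside $G_0$.

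\begin{lemma}\label{C1}
We have $X\in\cD$, $T\in\Syl_2(C)$ and $C_1/Z_1X\cong\Alt(6)$. Furthermore, $C_1=N_{P_1}(X)$ is a maximal subgroup of $P_1$.
\end{lemma}

\begin{proof}
The centre of $P_1/Q_1$ normalizes $S/Q_1$ and so equals $XQ_1/Q_1$. Hence $N_{P_1}(X)=C_1$ and, by the Frattini Argument, $P_1=Q_1C_1$. In particular $5$ divides $|C|$, and $X\in\cD$ by Lemma~\ref{Suzfacts}(1). Since $3^3$ does not divide $|\GL_4(2)|$, the group $P_1/Q_1$ is not faithful on $Z_1$, and so $X$ centralizes $Z_1$. By coprime action, $T$ covers $S/Q_1$, which has order $2^3$. As $|C|_2=2^7$, it follows that $T\in\Syl_2(C)$ and $C_{Q_1}(X)=Z_1$. Thus $C_1/Z_1X\cong\Alt(6)$.

Now $X$ acts fixed-point-freely on $Q_1/Z_1$, which has order $2^6$. Every chief factor of $P_1$ in $Q_1/Z_1$ is therefore a faithful module for $P_1/Q_1$ of even dimension, and so has dimension greater than $4$. Hence $Q_1/Z_1$ is a chief factor and $C_1$ is maximal in $P_1$.
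\end{proof}

We identify $C/X$ with $U$, and $T$ with its image in $U$.

\begin{lemma}\label{subamalgam}
There is an element $n\in P_{23}$ which inverts $X$. Setting $C_2=C_1^n$, the following hold.
\begin{enumerate}
\item $P_{23}=\langle B,n\rangle$.
\item In the notation of Lemma~\ref{USylow}, we may take $E_1=Z_1$, $E_2=Z_1^n$ and $U_i=C_i/X$ for $1\le i\le3$.
\item $C_1\cap C_2\le P_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{parabolics}(4), $B/Q_2=\Alt(4)\times2$ and $XQ_2/Q_2$ lies in the factor $\Alt(5)$ of $P_2/Q_2$. So the Frattini Argument provides $n$. By Lemma~\ref{C1}, $n\notin P_1$, and (1) holds because $|P_{23}:B|$ is prime.

The centralizer of $XQ_2/Q_2$ in $P_{23}/Q_2$ is contained in $B/Q_2$. Hence $C\cap P_{23}=T\times X$, and $n$ normalizes $T$. Thus $C_1/X$ and $C_2/X$ are subgroups of order $5760$ which contain $T$ and normalize $Z_1$ and $Z_1^n$ respectively. Also $Z_1^n\neq Z_1$, as $n\notin P_1$. Since $z\in Z(T)$ and $C_3=C_C(z)$, part (2) follows from Lemma~\ref{USylow}.

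The image of $C\cap P_2$ in $P_2/Q_2$ is the centralizer $3\times\Sym(3)$ of $XQ_2/Q_2$. This lies in $P_{12}/Q_2$ but not in $B/Q_2$. As $n$ normalizes $C\cap P_2$, we obtain
$$TX<C\cap P_2\le C_1\cap C_2<C_1.$$
Every subgroup strictly between $TX$ and $C_1$ has order $3|TX|$. So $C_1\cap C_2=C\cap P_2$.
\end{proof}

The next lemma supplies the subgroup which links Theorem~\ref{closure} to the rest of $\cA$.

\begin{lemma}\label{A4}
There is a subgroup $A\cong\Alt(4)$, generated by $X$ and a member of $\cD$ at distance $4$ from $X$, such that $L=C_{G_0}(A)$ satisfies $T\cap L\in\Syl_2(L)$. Furthermore,
$$A\le P_1\cap P_1^n\cap P_2\cap P_3.$$
\end{lemma}

\begin{proof}
By Lemma~\ref{chain}(1) and Sylow's Theorem applied in $C$, we may choose $A$ as in the first statement. Then $\PSL_3(4)\cong L\le C$ and $L\cap X=1$. By Lemmas~\ref{L34} and \ref{subamalgam}(2), $L$ contains $Z_1$ and $Z_1^n$. So $A$ centralizes $Z_1$, $Z_1^n$, $Z_2$ and $Z_3$, and Lemma~\ref{parabolics}(2) completes the proof.
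\end{proof}

We fix such $n$, $A$ and $L$, and put $L_i=L\cap C_i$ for $i=1,2$. Thus $L=\langle L_1,L_2\rangle$, and the images of $L$, $L_1$ and $L_2$ in $U$ are as in Lemma~\ref{L34}.

For the remainder of the paper, $G=\Gamma/N$ where $N$ is a normal subgroup of finite index in $\Gamma$ with $N\le K$. Let $\pi:G\to G_0$ and $\sigma:P_1\cup P_2\cup P_3\to G$ be the natural maps. So $\pi(\sigma(x))=x$ for all $x\in P_1\cup P_2\cup P_3$. Our aim is to show that $\pi$ is an isomorphism.

\begin{lemma}\label{generation}
We have $G=\langle\sigma(P_1),\sigma(n)\rangle=\langle\sigma(X)^G\rangle$.
\end{lemma}

\begin{proof}
The first equality follows from Lemmas~\ref{parabolics}(1) and \ref{subamalgam}(1). By Lemma~\ref{parabolics}(5), $\langle X^{P_3}\rangle$ covers both $P_3/Q_3$ and $Q_3/Z_3$, and so equals $P_3$. Hence $\langle\sigma(X)^G\rangle$ contains $\sigma(B)$. By the Frattini Argument, $\langle B^{P_i}\rangle=P_i$ for each $i$, and this gives the second equality.
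\end{proof}

Define a homomorphism $\sigma':P_1^n\to G$ by $\sigma'(x^n)=\sigma(x)^{\sigma(n)}$ for $x\in P_1$. Since $n\in P_{23}$, the maps $\sigma$ and $\sigma'$ agree on $P_1^n\cap P_2$ and on $P_1^n\cap P_3$. Set
$$\wt C=\langle\sigma(C_1),\sigma'(C_2),\sigma(C_3)\rangle,\quad\wt H=\langle\wt C,\sigma(n)\rangle,\quad\wt L=\langle\sigma(L_1),\sigma'(L_2)\rangle.$$
Then $\pi$ maps these groups onto $C$, $H$ and $L$ respectively.

\begin{lemma}\label{commute}
$\sigma(A)$ centralizes $\wt L$.
\end{lemma}

\begin{proof}
By Lemma~\ref{A4}, $A$ and $L_1$ are commuting subgroups of $P_1$, while $A$ and $L_2$ are commuting subgroups of $P_1^n$. Also $\sigma'(A)=\sigma(A)$, as $A\le P_1^n\cap P_2$.
\end{proof}

We come to the only place in the proof where the finiteness of $G$ is essential.

\begin{lemma}\label{Rtrivial}
The map $\pi$ restricts to an isomorphism from $\wt H$ to $H$. Furthermore, $\sigma(H\cap P_3)\le\wt H$.
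\end{lemma}

\begin{proof}
Since $n$ normalizes $C_3$ and $n^2\in C_3$, the element $\sigma(n)$ normalizes $\wt C$ and $|\wt H:\wt C|=2$. Also $H\cap P_3=C_3\langle n\rangle$. So it suffices to show that $R=\wt C\cap\ker\pi$ is trivial.

By Lemma~\ref{subamalgam}(3), the maps $\sigma|_{C_1}$, $\sigma'|_{C_2}$ and $\sigma|_{C_3}$ agree wherever two of them are defined. Hence $\sigma(X)\le Z(\wt C)$, and $\wt C/\sigma(X)$ is a finite completion of $\{U_1,U_2,U_3\}$. Let $\theta:\Lambda\to\wt C/\sigma(X)$ be the corresponding epimorphism. Its composite with the map induced by $\pi$ is the natural map $\Lambda\to U$. Therefore
$$\theta(\Lambda_0)=R\sigma(X)/\sigma(X)\quad\text{and}\quad\theta(M)=\wt L\sigma(X)/\sigma(X).$$
Theorem~\ref{closure} gives $R\le\wt L\sigma(X)$ and $R\le[R,\wt C]\sigma(X)$. Applying $\pi$, and recalling that $L\cap X=1$, we deduce that
$$R\le\wt L\quad\text{and}\quad R=[R,\wt C].$$

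By Lemma~\ref{commute}, $\sigma(A)$ centralizes $R$. Also $R$ is normalized by $\sigma(C_1)$ and by $\sigma(n)$. Since $A$ does not centralize $X$, Lemmas~\ref{C1} and \ref{A4} imply that $P_1=\langle C_1,A\rangle$. Hence $R$ is normal in $G$ by Lemma~\ref{generation}. Now $C_G(R)$ is a normal subgroup of $G$ containing $\sigma(X)$, and so $C_G(R)=G$ by the same lemma. Thus $R=[R,\wt C]=1$.
\end{proof}

\section{The cosets of $\wt H$}

We keep the notation of Section~4. Let $\cE$ be the set of right cosets of $\wt H$ in $G$, and define $\rho:\cE\to\cD$ by $\rho(\wt Hg)=X^{\pi(g)}$. We shall make $\cE$ into a graph to which Lemma~\ref{cover} applies. The edges and triangles are all found inside $P_3$, and so we set
$$\cP=\{Y\in\cD\mid Y\le P_3\}.$$

\begin{lemma}\label{transitive} The following hold.
\begin{enumerate}
\item $P_3$ is transitive on $\cP$, on the ordered pairs of adjacent members of $\cP$, and on the ordered pairs of members of $\cP$ which are at distance $4$ in $\cD$.
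\item Any two adjacent members of $\cP$ have a common neighbour in $\cP$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take two vertices, or two ordered pairs, of one of the kinds in (1). By Lemma~\ref{Suzfacts}(4), some $g\in G_0$ maps the first to the second. Then $z$ and $z^g$ are involutions centralizing the second. As $P_3=C_{G_0}(z)$, it is enough to show that they are conjugate in the stabilizer of the second. For a vertex this holds since $U$ has one class of involutions. For adjacent vertices it follows from Lemmas~\ref{Suzfacts}(5) and \ref{point}(1). For vertices at distance $4$ it follows from Lemma~\ref{chain}(1), since $\PSL_3(4)$ has one class of involutions.

For (2) we may take the two members to be $X$ and $Y$. By Lemma~\ref{point}(2), $z$ normalizes a common neighbour $Y'$ of $X$ and $Y$. Applying Lemma~\ref{point}(1) to $N_C(Y')/X$ shows that $z$ centralizes $Y'X/X$. Hence $z$ centralizes $Y'$, and $Y'\in\cP$.
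\end{proof}

For $Y=X^x\in\cP$, with $x\in P_3$, put $\wh Y=\wt H\sigma(x)$. This is well defined by Lemma~\ref{Rtrivial}. We have $\rho(\wh Y)=Y$, and the map $Y\mapsto\wh Y$ intertwines the actions of $P_3$ and $\sigma(P_3)$.

\begin{lemma}\label{transport}
Suppose that $Y,Y'\in\cP$ are at distance $4$. If $g\in G$ fixes $\wh Y$ and $\pi(g)$ centralizes $\langle Y,Y'\rangle$, then $g$ fixes $\wh{Y'}$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{transitive}(1) and \ref{A4}, we may suppose that $Y=X$ and $Y'=X^a$ with $a\in A$. Then $g\in\wt H$ and $\pi(g)\in L$, so $g\in\wt L$ by Lemma~\ref{Rtrivial}. Hence $g$ commutes with $\sigma(a)$ by Lemma~\ref{commute}, and so fixes $\wh X\sigma(a)=\wh{Y'}$.
\end{proof}

\begin{lemma}\label{edge}
There is a neighbour $Y\in\cP$ of $X$ such that $\pi$ maps the stabilizer of $\wh Y$ in $\wt H$ onto $N_H(Y)$.
\end{lemma}

\begin{proof}
Let $F\times D$ be as in Lemma~\ref{chain}(2). An involution of $D$ centralizes a member of $\cD$ and is therefore conjugate to $z$. So we may suppose that $z\in D$, and then $F\le P_3$. By Lemma~\ref{transitive}(1), we may further suppose that $X=\langle(1,2,3)\rangle$. Let $Y=\langle(4,5,6)\rangle$, and let $V\le N_H(Y)$ be the image under $\pi$ of the stabilizer of $\wh Y$ in $\wt H$.

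By the definition of $\wh X$ and $\wh Y$, we have $N_H(Y)\cap P_3\le V$. Let $d\in D$ have order $3$ and choose $g\in\wt H$ with $\pi(g)=d$. As $d$ centralizes $F$, three applications of Lemma~\ref{transport} along the sequence in Lemma~\ref{chain}(2) show that $g$ fixes $\wh Y$. So $d\in V$. Thus $V$ contains the centralizer of $z$ in $N_C(Y)$, together with an element of order $3$ in $N_C(Y)$ which is inverted by $z$. Lemma~\ref{point}(3), applied to $N_C(Y)/X$, gives $N_C(Y)\le V$. Finally, $(1,2)(4,5)$ lies in $N_H(Y)\cap P_3$ and inverts $X$. Hence $V=N_H(Y)$.
\end{proof}

Fix $Y$ as in Lemma~\ref{edge}, and take the edges of $\cE$ to be the images of $\{\wh X,\wh Y\}$ under $G$. Then $\rho$ is a graph morphism.

\begin{lemma}\label{component}
The map $\rho$ restricts to an isomorphism from each connected component of $\cE$ onto $\cD$.
\end{lemma}

\begin{proof}
By Lemma~\ref{transitive}(1), adjacent members of $\cP$ give adjacent vertices of $\cE$, and some element of $\sigma(P_3)$ interchanges $\wh X$ and $\wh Y$. So the neighbours of $\wh X$ form a single $\wt H$-orbit. By Lemmas~\ref{Rtrivial} and \ref{edge}, $\rho$ maps them bijectively to the neighbours of $X$. By Lemma~\ref{transitive}(2), some edge of $\cD(X)$ is the image of an edge of $\cE(\wh X)$. Since $H$ is transitive on the edges of $\cD(X)$ by Lemma~\ref{Suzfacts}(5), this is true of every edge. Hence $\rho$ maps $\cE(\wh X)$ isomorphically onto $\cD(X)$. As $G$ is transitive on $\cE$, Lemma~\ref{cover} applies.
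\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
Let $G_1$ be the stabilizer in $G$ of the component of $\cE$ containing $\wh X$. Then $G_1$ contains $\wt H$ and is transitive on this component. By Lemmas~\ref{Rtrivial} and \ref{component}, $|G_1|=|\cD||H|=|G_0|$.

We claim that $C_{Q_3}(Y)\not\le C_1$. Otherwise, as $X$ and $Y$ are conjugate in $P_3$, we have $C_{Q_3}(Y)=C_{Q_3}(X)$. By Lemma~\ref{parabolics}(5) and coprime action, the group $XY$ of order $9$ then acts faithfully on $Q_3/C_{Q_3}(X)$. The centralizers of elements of order $3$ in $\PSU_4(2)$ have orders $648$, $108$ and $54$ \cite{Atlas}, and so $|TQ_3/Q_3|\le2^3$. Hence $|C_{Q_3}(X)|\ge2^4$ and $|Q_3/C_{Q_3}(X)|\le2^3$. Since $9$ does not divide $|\GL_3(2)|$, the claim holds.

Now $C_{Q_3}(Y)\le S\le P_1$, so $P_1=\langle C_1,C_{Q_3}(Y)\rangle$ by Lemma~\ref{C1}. The group $\sigma(C_{Q_3}(Y))$ fixes $\wh Y$, while $\sigma(C_1)$ and $\sigma(n)$ fix $\wh X$. All three therefore lie in $G_1$, and Lemma~\ref{generation} gives $G=G_1$. Thus $\pi$ is an isomorphism and $N=K$.

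An arbitrary non-trivial finite completion of $\cA$ has the form $\Gamma/N_1$, where $N_1$ is a proper normal subgroup of finite index. Taking $N=N_1\cap K$ shows that $K\le N_1$. As $\Gamma/K$ is simple, $N_1=K$ and $\Gamma/N_1\cong\Suz$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Simple}]
The coset complex of $\Gamma$ with respect to $P_1$, $P_2$ and $P_3$ is the universal cover of the corresponding finite complex for $G_0$, and $K$ is its group of covering transformations \cite[Chapter II.12]{BH}. By Lemma~\ref{parabolics}(6) and \cite{TitsLocal}, this cover is a thick building of type $\wt C_2$. So $K$ acts freely and cocompactly on an irreducible two-dimensional Euclidean building. In particular, $K$ is infinite, finitely presented and torsion-free.

A subgroup of finite index in $K$ contains a normal subgroup of finite index in $\Gamma$, and so equals $K$ by the proof of Theorem~\ref{Main}. Theorem~\ref{NST} now shows that $K$ is simple. This is (1).

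A non-trivial normal subgroup of $\Gamma$ which did not contain $K$ would meet $K$ trivially, and so would be isomorphic to $\Suz$. This is impossible, as a finite subgroup of $\Gamma$ fixes a vertex of the building and therefore embeds in some $P_i$. Hence (2) holds.

Finally, by Mal'cev's Theorem, a linear image of the finitely generated group $K$ is residually finite. Since $K$ has no non-trivial finite quotients, any such image is trivial, and this proves (3).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aschbacher} M. Aschbacher, \emph{Sporadic groups}, Cambridge Tracts in Mathematics 104, Cambridge University Press, 1994.

\bibitem{BCL} U. Bader, P.-E. Caprace and J. L\'ecureux, On the linearity of lattices in affine buildings and ergodicity of the singular Cartan flow, \emph{J. Amer. Math. Soc.} 32 (2019), 491--562.

\bibitem{BHR} J. N. Bray, D. F. Holt and C. M. Roney-Dougal, \emph{The maximal subgroups of the low-dimensional finite classical groups}, London Math. Soc. Lecture Note Series 407, Cambridge University Press, 2013.

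\bibitem{BH} M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{BCN} A. E. Brouwer, A. M. Cohen and A. Neumaier, \emph{Distance-regular graphs}, Springer, 1989.

\bibitem{BJK} A. E. Brouwer, A. Juri\v si\'c and J. H. Koolen, Characterization of the Patterson graph, \emph{J. Algebra} 320 (2008), 1878--1886.

\bibitem{BM} M. Burger and S. Mozes, Lattices in product of trees, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 92 (2000), 151--194.

\bibitem{Atlas} J. H. Conway, R. T. Curtis, S. P. Norton, R. A. Parker and R. A. Wilson, \emph{Atlas of finite groups}, Oxford University Press, 1985.

\bibitem{Kantor81} W. M. Kantor, Some geometries that are almost buildings, \emph{European J. Combin.} 2 (1981), 239--247.

\bibitem{Kantor85} W. M. Kantor, Some exceptional $2$-adic buildings, \emph{J. Algebra} 92 (1985), 208--223.

\bibitem{Kantor86} W. M. Kantor, Generalized polygons, SCABs and GABs, in \emph{Buildings and the geometry of diagrams (Como, 1984)}, Lecture Notes in Math. 1181, Springer, 1986, 79--158.

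\bibitem{KLT} W. M. Kantor, R. A. Liebler and J. Tits, On discrete chamber-transitive automorphism groups of affine buildings, \emph{Bull. Amer. Math. Soc.} 16 (1987), 129--133.

\bibitem{Kneser56} M. Kneser, Orthogonale Gruppen \"uber algebraischen Zahlk\"orpern, \emph{J. Reine Angew. Math.} 196 (1956), 213--220.

\bibitem{Kneser79} M. Kneser, Normalteiler ganzzahliger Spingruppen, \emph{J. Reine Angew. Math.} 311/312 (1979), 191--214.

\bibitem{LW} J. L\'ecureux and S. Witzel, The Normal Subgroup Theorem for lattices on two-dimensional Euclidean buildings, arXiv:2605.06163.

\bibitem{MVW} C. R. Matthews, L. N. Vaserstein and B. Weisfeiler, Congruence properties of Zariski-dense subgroups I, \emph{Proc. London Math. Soc.} 48 (1984), 514--532.

\bibitem{OMeara} O. T. O'Meara, \emph{Introduction to quadratic forms}, Springer, 1963.

\bibitem{PlR} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

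\bibitem{PrR1} G. Prasad and A. S. Rapinchuk, Computation of the metaplectic kernel, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 84 (1996), 91--187.

\bibitem{PrR2} G. Prasad and A. S. Rapinchuk, Developments on the congruence subgroup problem after the work of Bass, Milnor and Serre, arXiv:0809.1622.

\bibitem{Radu} N. Radu, New simple lattices in products of trees and their projections, \emph{Canad. J. Math.} 72 (2020), 1624--1690.

\bibitem{RonanSmith} M. A. Ronan and S. D. Smith, $2$-local geometries for some sporadic groups, in \emph{The Santa Cruz Conference on Finite Groups}, Proc. Sympos. Pure Math. 37, Amer. Math. Soc., 1980, 283--289.

\bibitem{Serre} J.-P. Serre, \emph{Abelian $l$-adic representations and elliptic curves}, Benjamin, 1968.

\bibitem{TitsCorvallis} J. Tits, Reductive groups over local fields, in \emph{Automorphic forms, representations and $L$-functions}, Proc. Sympos. Pure Math. 33, Part 1, Amer. Math. Soc., 1979, 29--69.

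\bibitem{TitsLocal} J. Tits, A local approach to buildings, in \emph{The geometric vein}, Springer, 1981, 519--547.

\bibitem{TMW} T. Titz Mite and S. Witzel, Non-residually finite $\wt C_2$-lattices, arXiv:2509.05054.

\bibitem{Wilson} R. A. Wilson, The complex Leech lattice and maximal subgroups of the Suzuki group, \emph{J. Algebra} 84 (1983), 151--188.

\bibitem{Wise} D. T. Wise, Complete square complexes, \emph{Comment. Math. Helv.} 82 (2007), 683--724.

\bibitem{Yoshiara} S. Yoshiara, A lattice theoretical construction of a GAB of the Suzuki sporadic simple group, \emph{J. Algebra} 112 (1988), 198--239.

\end{thebibliography}

\end{document}
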